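# Computational Hardness of Smale's Seventh Problem on Surfaces Close to the Sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale's seventh problem asks for a polynomial-time algorithm which, given $n$, places $n$ points on the sphere with logarithmic energy within $O(\log n)$ of the minimum. We construct a fixed strictly convex surface, arbitrarily close to the sphere in $C^{2,\alpha}$, on which such an algorithm exists if and only if every unary NP search problem is solvable in polynomial time. In particular none exists unless $\mathrm{EXP}=\mathrm{NEXP}$. The tolerance $O(\log n)$ may be relaxed to $O(n^{1-\delta})$. We also prove hardness on the round sphere with a fixed $C^\infty$ external field. The proofs use the recently obtained universal optimality of the triangular lattice.

**AMS Classification:** Primary 31C20, 68Q17; Secondary 52A40, 82B21.

**Keywords:** Smale's seventh problem; Logarithmic energy; Fekete points; Coulomb gas; Triangular lattice; Crystallization; Maximum cut.

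## 1. Introduction

Let $M\subset\mathbb R^3$ be a closed surface. The logarithmic energy of $X=(x_1,\dots,x_n)\in M^n$ is
$$E_{\log}(X):=-\sum_{i\ne j}\log\|x_i-x_j\|.$$
Its minimizers are the Fekete points of $M$, and we call $E_{\log}(X)-\min_{M^n}E_{\log}$ the *excess* of $X$. Following his work with Shub on well-conditioned polynomials [19], Smale asked the next question for the unit sphere $M=\mathbb S^2$.

**Problem 1.1** (Smale, [20]). *Can one find, in time polynomial in $n$, a configuration of $n$ points with excess $O(\log n)$?*

Much of the work on this problem concerns the value of the minimum. Bétermin and Sandier [3] proved that on $\mathbb S^2$ it equals
$$\Big(\frac12-\log2\Big)n^2-\frac n2\log n+Cn+o(n).$$
They also showed that $C$ has the value predicted by Brauchart, Hardin and Saff [5] exactly when the triangular lattice minimizes the renormalized energy of Sandier and Serfaty [18]. This minimality was obtained in 2026 in preprints of OpenAI [13, 14], and Muratov and Simon [11] have announced a proof with rigidity estimates. On the constructive side, Beltrán [2] gave an exponential-time algorithm. Kabra et al. [10] gave a linear-time construction which, under a locality assumption, comes within $O(n^{2/3})$ of the three terms above.

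Here we show that Problem 1.1 becomes intractable, under a standard complexity assumption, after an arbitrarily small deformation of the sphere. For $h\in C^2(\mathbb S^2)$ let
$$M_h:=\{e^{h(\omega)}\omega:\ \omega\in\mathbb S^2\}.$$
If $\|h\|_{C^2}$ is small, $M_h$ is strictly convex, with principal curvatures close to $1$.

Algorithms are deterministic Turing machines, and they describe a point of $M_h$ by a rational vector pointing to it. (Smale uses real-number machines. If these may contain arbitrary real constants, one constant can store a table of answers.) We call a function on $\mathbb S^2$ *effective* if its value in a rational direction can be computed within $1/j$ in time polynomial in $j$ and in the length of the input.

A *unary NP search problem* is given by a polynomial-time relation $\mathcal R(1^j,y)$, where the length of $y$ is polynomially bounded in $j$. The task is to find $y$ whenever one exists. Consider the assertion

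**(U)** *Every unary NP search problem is solvable in time polynomial in $j$.*

One has $\mathrm P=\mathrm{NP}\Rightarrow(\mathrm U)\Rightarrow\mathrm E=\mathrm{NE}\Rightarrow\mathrm{EXP}=\mathrm{NEXP}$ (see [4] for the middle implication). All four statements are generally believed to be false.

**Theorem 1.2.** *For every $\delta\in(0,1)$ there is $\alpha>0$ with the following property. For every $\varepsilon_0>0$ there is an effective function $h$ with $\|h\|_{C^{2,\alpha}}<\varepsilon_0$, supported in a cap of radius $\varepsilon_0$ and $C^\infty$ outside one point, such that the following are equivalent:*

1. *configurations on $M_h$ with excess at most $1$ can be found in time polynomial in $n$;*
2. *the same holds with excess $O(\log n)$, that is, Problem 1.1 has a positive answer on $M_h$;*
3. *the same holds with excess $O(n^{1-\delta})$;*
4. *(U) holds.*

In the class $C^2$, a single surface excludes every power saving.

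**Theorem 1.3.** *For every $\varepsilon_0>0$ there is an effective $h$ with $\|h\|_{C^2}<\varepsilon_0$ such that, unless $\mathrm{EXP}=\mathrm{NEXP}$, no polynomial-time algorithm achieves excess $O(n^{1-\delta})$ on $M_h$ for any $\delta>0$.*

For weighted Fekete points the data can be taken smooth.

**Theorem 1.4.** *For every $\varepsilon_0>0$ there is an effective $\mathcal V\in C^\infty(\mathbb S^2)$ with $\|\mathcal V\|_{C^1}<\varepsilon_0$ such that, unless $\mathrm{EXP}=\mathrm{NEXP}$, no polynomial-time algorithm minimizes $E_{\log}(X)+(n-1)\sum_i\mathcal V(x_i)$ on $(\mathbb S^2)^n$ within $O(\log n)$.*

These results do not decide Problem 1.1 on the round sphere without field. They show that, unless (U) holds, a positive solution must use a property which a $C^{2,\alpha}$-small deformation can destroy. The only deep analytic input is Theorem 2.1 below, which we quote from the computer-assisted preprint [13].

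The closest hardness results we know concern the selection of points from a finite set given as input. Emmerich [6] treats the Riesz $2$-energy in the plane, by reduction from the Ising problem of Barahona [1]. In our setting the surface is fixed, all points move freely, and $n$ is the only input. NP-hardness is then not to be expected, because the answers can be supplied as advice (see Navarro and Emmerich [12]). The use of $\mathrm{EXP}\ne\mathrm{NEXP}$ for a system specified only by its size follows Gottesman and Irani [9].

The idea is to engrave on the sphere a very shallow triangular pattern. Since the triangular lattice is already optimal, the pattern suffices to fix its position. The pinned crystal is soft, so a second shallow perturbation gives small clusters of points two preferred positions. These clusters interact as dipoles, and a suitable arrangement of dipoles encodes the maximum cut problem. Different instances are engraved at different scales.

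Section 2 derives from Theorem 2.1 the elastic properties of the lattice, and Section 3 treats the dipoles. Section 4 contains a gluing lemma, which takes the place of the screening of [18]. The planar construction is carried out in Section 5 and transferred to surfaces in Section 6. The three theorems are deduced in Section 7, except for the implication $4\Rightarrow1$, which is left to the Appendix.

We identify $\mathbb R^2$ with $\mathbb C$, so that $a\cdot b$ is the scalar product and $ab$ the complex product. We write $B_r=B(0,r)$, and $c,C$ denote positive constants. For a finite family $W=(w_i)$ in the plane,
$$H_U(W):=-\sum_{i\ne j}\log|w_i-w_j|+2\sum_iU(w_i).$$

## 2. The Triangular Lattice

### 2.1. Minimality and harmonic approximation

Let $\Lambda$ be the triangular lattice of density one, and $g_t(x)=e^{-t|x|^2}$.

**Theorem 2.1** ([13], see also [7, Section 1]). *For every $t>0$ and every periodic planar configuration of density one, the average over its points $x$ of $\sum_{y\ne x}g_t(x-y)$ is at least $\sum_{p\in\Lambda\setminus\{0\}}g_t(p)$.*

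The periodic function
$$\varphi_\Lambda(x):=\int_0^\infty\Big(\sum_{p\in\Lambda}g_t(x-p)-\frac\pi t\Big)\frac{dt}{2t}$$
solves $\Delta\varphi_\Lambda=2\pi(1-\sum_p\delta_p)$. For finite $\Lambda_0\subset\Lambda$ let $U_{\Lambda_0}:=\varphi_\Lambda+\sum_{p\in\Lambda_0}\log|\cdot-p|$. We equip displacements $u:\Lambda\to\mathbb R^2$ with the $\ell^2$ norm, and for finitely supported $u$ we set
$$\langle Au,u\rangle:=\pi\|u\|^2-\sum_{p\ne q}\operatorname{Re}\frac{u_pu_q}{(p-q)^2}.$$

**Lemma 2.2.** *Let $\Lambda_0\subset\Lambda$ be finite and $U=U_{\Lambda_0}$. For every family $Z$ of $\#\Lambda_0$ points,*
$$H_U(Z)\ge H_U(\Lambda_0).\tag{2.1}$$
*If $u$ is supported in $\Lambda_0$ and $\|u\|\le1/10$, then, uniformly in $\Lambda_0$,*
$$H_U\big((p+u_p)_{p\in\Lambda_0}\big)=H_U(\Lambda_0)+\langle Au,u\rangle+O(\|u\|^3).\tag{2.2}$$

*Proof.* Replace $\Lambda_0$ by $Z$ in $\Lambda$. The resulting change of $\sum_{x\neq y} g_t(x-y)$ is an absolutely convergent sum. It is nonnegative, as one sees by repeating the replacement with period $j\Lambda$, applying Theorem 2.1, and letting $j\to\infty$. As in [15], we integrate against $dt/2t$. Since
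$$\int_0^\infty\big(g_t(x)-g_t(y)\big)\frac{dt}{2t}=\log\frac{|y|}{|x|},$$
this gives (2.1).

The function $\gamma=\varphi_\Lambda+\log|\cdot|$ has Laplacian $2\pi$ near $0$ and sixfold symmetry. Hence $\gamma(u)=\gamma(0)+\frac\pi2|u|^2+O(|u|^3)$. With $x=p-q$, the energy difference in (2.2) equals
$$2\sum_p\big(\gamma(u_p)-\gamma(0)\big)-\sum_{p\ne q}\log\frac{|x+u_p-u_q|\,|x|}{|x+u_p|\,|x-u_q|}.$$
The last logarithm is $\operatorname{Re}(u_pu_q/x^2)+O\big((|u_p|^3+|u_q|^3)|x|^{-3}\big)$, and (2.2) follows. ∎

### 2.2. Green function of the pinned lattice

The vibrations of this lattice were studied by Tkachenko [21]. We need the following estimates.

**Lemma 2.3.** *The form $A$ defines a bounded nonnegative operator on $\ell^2(\Lambda;\mathbb R^2)$. For $0<\mu\le1/2$, the inverse $G=(A+\mu)^{-1}$ is the convolution with a matrix kernel satisfying*
$$e\cdot G(x)e\ge c\log(1/\mu)-C\log(2+|x|)\qquad(|e|=1),\tag{2.3}$$
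$$a\cdot G(x)b=\beta\operatorname{Re}\frac{ab}{x^2}+O\Big(\frac{|a||b|}{\mu^5|x|^3}\Big)\qquad(x\neq0),\qquad\beta:=\frac1{\mu(\mu+2\pi)}.\tag{2.4}$$

*Proof.* **Step 1: The symbol.** Let $\Lambda^*=\{\eta:\eta\cdot\Lambda\subset2\pi\mathbb Z\}$, and let $\xi$ range over its Voronoi cell at the origin. The second variation of the Gaussian energy has symbol
$$\hat A_t(\xi)=\sum_{p\in\Lambda}(1-\cos\xi\cdot p)\,D^2g_t(p).$$
This matrix is nonnegative by the preceding proof. Put $\hat A=\int_0^\infty\hat A_t\,dt/2t$, and let $P_\xi$ be the orthogonal projection on $\mathbb R\xi$. Poisson summation for $t<1$ gives
$$\hat A(\xi)=2\pi\sum_{\eta\in\Lambda^*}e^{-|\xi+\eta|^2/4}P_{\xi+\eta}-2\pi\sum_{\eta\in\Lambda^*\setminus\{0\}}e^{-|\eta|^2/4}P_\eta+\int_1^\infty\hat A_t(\xi)\frac{dt}{2t}.$$
Thus $\hat A$ is bounded, and smooth outside $\Lambda^*$. Near $0$, the difference $\hat A(\xi)-2\pi P_\xi$ is smooth and even, and it vanishes at $0$. It is therefore $O(|\xi|^2)$.

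Since $\hat A_t\ge0$, Fubini's theorem applies. The Fourier coefficient of $\hat A$ is then $D^2\log|\cdot|(p)$ at $p\ne0$, and $D^2\gamma(0)=\pi\,\mathrm{Id}$ at $0$. So $\hat A$ is the symbol of $A$.

We claim that $\hat A(\xi)\ge c|\xi|^2$. We have $D^2g_t(p)=(4t^2p\otimes p-2t\,\mathrm{Id})g_t(p)$. Given a unit vector $e$, two of the three nearest-neighbour directions satisfy $|p\cdot e|\ge c$. They form a basis of $\Lambda$, so their factors $1-\cos\xi\cdot p$ add up to at least $c|\xi|^2$. If $r_0$ is the minimal distance in $\Lambda$, it follows for $t\ge1$ that
$$e\cdot\hat A_t(\xi)e\ge(ct^2-Ct)\,e^{-tr_0^2}|\xi|^2.$$
Integrating over a unit interval of large values of $t$ proves the claim.

**Step 2: Proof of (2.3).** Let $f\perp\xi$ be a unit vector. By the Cauchy–Schwarz inequality,
$$e\cdot(\hat A+\mu)^{-1}e\ge\frac{(e\cdot f)^2}{f\cdot(\hat A+\mu)f}\ge\frac{(e\cdot f)^2}{C|\xi|^2+\mu}.$$
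Hence $e\cdot G(0)e\ge c\log(1/\mu)$. By the claim,
$$|G(0)-G(x)|\le C\int(1-\cos\xi\cdot x)|\xi|^{-2}\,d\xi\le C\log(2+|x|).$$

**Step 3: Proof of (2.4).** Let $\chi_0$ be a smooth cutoff supported inside the Voronoi cell and equal to $1$ near $0$. By the resolvent identity, the derivatives of order $j\le3$ of
$$(\hat A+\mu)^{-1}-\chi_0\,(2\pi P_\xi+\mu)^{-1}$$
are $O(\mu^{-5}|\xi|^{2-j})$. This function thus lies in $W^{3,1}(\mathbb R^2/\Lambda^*)$, and its Fourier coefficients are $O(\mu^{-5}|x|^{-3})$.

Finally $(2\pi P_\xi+\mu)^{-1}=\mu^{-1}\mathrm{Id}-2\pi\beta P_\xi$. Away from the origin, its inverse Fourier transform is $-\beta D^2\log|x|$, which is the main term of (2.4). The factor $\chi_0$ convolves it with a Schwartz function of integral one, and this changes it by $O(\mu^{-1}|x|^{-3})$. ∎

## 3. Dipoles and Maximum Cuts

From now on $m$ is a large power of $2$. Let $\mathcal G$ be a simple graph with vertices $1,\dots,m$ and at most $m$ edges $e_1,e_2,\dots$. A cut is a choice of signs on the vertices. It is maximum if the number of edges joining equal signs is as small as possible.

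Let $N=m^8+1$. For $a=(v,j)\in\{1,\dots,m\}\times\mathbb Z/N\mathbb Z$ define
$$\zeta_a=\exp\Big(\frac v{m^5}+\frac{2\pi ij}N\Big),\qquad\lambda_a=1+\frac2N\sum_{l:\,v\in e_l}\frac{\cos(2\pi jl/N)}{\sqrt l},\qquad d_a=i\lambda_a\zeta_a.$$
Each vertex is thus represented by a ring of tangential dipoles. We have $|\zeta_a|\le2$ and $\frac12\le\lambda_a,|d_a|\le2$, and $|\zeta_a-\zeta_b|\ge1/N$ for $a\neq b$. For signs $\sigma_a=\pm1$ let
$$D(\sigma):=\sum_{a\ne b}\sigma_a\sigma_b\operatorname{Re}\frac{d_ad_b}{(\zeta_a-\zeta_b)^2}.$$

**Lemma 3.1.** *If $m$ is large and $D(\sigma)\ge\max D-1$, then $\sigma_{(v,j)}$ depends only on $v$ and defines a maximum cut of $\mathcal G$.*

*Proof.* Put $t_a=\sigma_a\lambda_a$ and $\hat t_v(l)=\sum_jt_{(v,j)}e^{2\pi ijl/N}$. The coefficient of $t_at_b$ in $D$ is $-\operatorname{Re}\frac y{(1-y)^2}$, where $y=\zeta_a/\zeta_b$. This expression is invariant under $y\mapsto1/y$.

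On one ring it equals $1/(4\sin^2(\pi(j-j')/N))$. The corresponding circulant matrix, with zero diagonal, has eigenvalues $\frac{N^2-1}{12}-\frac{l(N-l)}2$ for $0\le l<N$. Between different rings we use $y/(1-y)^2=\sum_{l\ge1}ly^l$ with $|y|<1$. The terms with $l>N/2$ contribute $o(1)$ in total, because $N/m^5\ge m^3$.

Since $\sum t_a^2$ does not depend on $\sigma$, we obtain $D(\sigma)=\mathrm{const}-\mathcal E(\sigma)+o(1)$ uniformly as $m\to\infty$, where
$$\mathcal E(\sigma)=\sum_{1\le l<N/2}l\sum_{v,v'}\Big(e^{-l|v-v'|/m^5}-\frac lN\delta_{vv'}\Big)\hat t_v(l)\overline{\hat t_{v'}(l)}.$$
For $0<r<1$, the eigenvalues of the matrix $(r^{|v-v'|})$ are at least $(1-r)/(1+r)$, the minimum of the Poisson kernel. For $r=e^{-l/m^5}$, concavity shows that this bound is
$$\tanh\frac l{2m^5}\ge\frac{2l}N\tanh\frac N{4m^5}\ge\frac{3l}{2N}.$$
Therefore, by Parseval's identity,
$$\mathcal E(\sigma)\ge\frac1{2N}\sum_v\sum_{1\le l<N/2}l^2|\hat t_v(l)|^2\ge\frac{N^2}{16\pi^2}\sum_{v,j}\big(t_{(v,j+1)}-t_{(v,j)}\big)^2.$$
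So $\mathcal E(\sigma)\ge N^2/(16\pi^2)$ if $\sigma$ changes sign on some ring.

Otherwise write $\sigma_v$ for its value on the ring $v$. For $1\le l<N/2$, the coefficient $\hat t_v(l)$ is $\sigma_v/\sqrt l$ if $v\in e_l$, and zero in all other cases. Hence
$$\mathcal E(\sigma)=4\,\#\{\text{edges joining equal signs}\}+O(m^{-2}).$$
This is at most $4m+1$, and the lemma follows. ∎

## 4. Gluing of Configurations

In this section $L\ge m^3$ and $\log L\le\sqrt m$.

**Definition 4.1.** A pair $(W,\varphi)$ is **tame** if:

- $W\subset B_{4L}$ has mutual distances at least $1/50$;
- $\Delta\varphi=2\pi(\rho-\sum_{w\in W}\delta_w)$ in $B_{4L}$, for a constant $\rho$ with $|\rho-1|\le2/L$;
- the truncation $\bar\varphi:=\varphi+\sum_{w\in W}\log\min(1,L|\cdot-w|)$ satisfies $|\bar\varphi|\le m$ in $B_{3L}$.

Its **external potential** is $U:=\varphi+\sum_{w\in W}\log|\cdot-w|$. We set $\mathcal D(\varphi):=\frac1{2\pi}\int_{B_L}|\nabla\bar\varphi|^2$.

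The pair $(\Lambda\cap B_{4L},\varphi_\Lambda)$ is tame. For any tame pair, $\Delta\bar\varphi=2\pi(\rho-\sum_w\bar\delta_w)$, where $\bar\delta_w$ is the uniform probability measure on $\partial B(w,1/L)$. Testing this equation against radial cutoffs gives
$$\#(W\cap B_s)=\pi s^2+O(mL)\qquad(s\le2L).\tag{4.1}$$
Subtracting the truncated logarithms of nearby points and using interior estimates gives $|\nabla\bar\varphi|\le Cm+C/\max(\operatorname{dist}(\cdot,W),1/L)$ in $B_{2L+1}$. Hence
$$\int_{B(x,1)}|\nabla\bar\varphi|^2\le Cm^2\qquad(x\in B_{2L}).\tag{4.2}$$

The next lemma combines two classical devices: taking the minimum of two supersolutions, and sampling independent points from a partition of a measure.

**Lemma 4.2.** *Let $(W,\varphi)$ and $(W',\varphi')$ be tame, and let $U$ be the external potential of the first pair. There is a random family $Z$ of $\#W$ points of $B_{4L}$ such that*
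$$\mathbb E\,H_U(Z)\le H_U(W)+\mathcal D(\varphi')-\mathcal D(\varphi)+Cm^2L^{3/2}.$$
*Moreover, the expected number of points of $Z$ in $B_{L+1}$ at distance more than $1/L$ from $W'$ is at most $CL^{3/2}$.*

*Proof.* **Step 1: Gluing the potentials.** Let $t=L^{-1/2}$, and define in $B_{3L}$
$$\psi:=\min\Big\{\bar\varphi,\ (1-t)\bar\varphi'-3m+\frac t{10}(|x|-L)_+^2\Big\}.$$
The second function has Laplacian at most $2\pi(1-t)\rho'+\frac25t\le2\pi\rho$. Hence $\Delta\psi\le2\pi\rho$. Moreover $\psi=(1-t)\bar\varphi'-3m$ in $B_L$, and $\psi=\bar\varphi$ outside $B_{L+\sqrt L}$.

Let $W_0=W\cap B_{L+\sqrt L+1}$ and $N_0=\#W_0$, and put
$$\nu=\sum_{w\in W_0}\bar\delta_w,\qquad\tilde\nu=\nu-\frac1{2\pi}\Delta(\psi-\bar\varphi).$$
The measure $\tilde\nu$ equals $\rho-\Delta\psi/2\pi$ near $\overline{B}_{L+\sqrt L}$ and equals $\nu$ outside this disc. It is therefore nonnegative, and its mass is $N_0$. It dominates $(1-t)\sum_{w'\in W'\cap B_{L-1}}\bar\delta_{w'}$.

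**Step 2: Energy of $\tilde\nu$.** Write $I(\nu)=-\iint\log|x-y|\,d\nu\,d\nu$ and $U_0=\varphi+\sum_{w\in W_0}\log|\cdot-w|$. On the supports of $\nu$ and $\tilde\nu$, the function $\bar\varphi$ is the sum of $U_0$ and the logarithmic potential of $\nu$. The potential of $\tilde\nu-\nu$ is the compactly supported Lipschitz function $\psi-\bar\varphi$. Integration by parts gives
$$I(\tilde\nu)-I(\nu)+2\int U_0\,d(\tilde\nu-\nu)=\frac1{2\pi}\int\big(|\nabla\psi|^2-|\nabla\bar\varphi|^2\big)\le\mathcal D(\varphi')-\mathcal D(\varphi)+Cm^2L^{3/2}.\tag{4.3}$$
Here we used (4.2) on $B_{L+\sqrt L}\setminus B_L$. By the mean value property,
$$I(\nu)+2\int U_0\,d\nu=H_{U_0}(W_0)+N_0\log L+O(1).\tag{4.4}$$

**Step 3: Sampling.** By (4.1) we can choose distinct points $w'_1,\dots,w'_{N_1}$ of $W'\cap B_{L-1}$ with $N_0-CL^{3/2}\le N_1\le N_0$. Write $\tilde\nu=\sum_{i=1}^{N_0}\nu_i$, where the $\nu_i$ are probability measures and $\nu_i\ge(1-t)\bar\delta_{w'_i}$ for $i\le N_1$.

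We always have $I(\nu_i)\ge-\log(4L)$. For $i\le N_1$ we have $I(\nu_i)\ge(1-t)^2\log L-2t\log(4L)$. Thus
$$\sum_iI(\nu_i)\ge N_0\log L-CL^{3/2}\log L.\tag{4.5}$$
Let $Z_0$ consist of independent points with laws $\nu_i$, and let $Z=Z_0\cup(W\setminus W_0)$. Then $H_U(Z)-H_U(W)=H_{U_0}(Z_0)-H_{U_0}(W_0)$, and
$$\mathbb E\,H_{U_0}(Z_0)=I(\tilde\nu)+2\int U_0\,d\tilde\nu-\sum_iI(\nu_i).$$
The energy bound follows from (4.3)–(4.5). The expected number of exceptional points is at most $N_0-N_1+tN_1\le CL^{3/2}$. ∎

**Corollary 4.3.** *If $(W',\varphi')$ is the lattice pair, then $\mathbb E\,H_U(Z)\le H_U(W)+Cm^2L^{3/2}$.*

*Proof.* Apply Lemma 4.2 with the two pairs exchanged. By (2.1), this gives $\mathcal D(\varphi_\Lambda)-\mathcal D(\varphi)\le Cm^2L^{3/2}$. ∎

## 5. Encoding a Graph in a Weak Potential

### 5.1. Construction

By (2.3) we can fix an integer $K_1\ge1$ such that, with $\varepsilon=m^{-K_1}$,
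$$e\cdot G(x)e\ge1\qquad\text{for }|e|=1,\quad|x|\le2m,\quad\mu\in[\varepsilon/2,2\varepsilon].\tag{5.1}$$
For a large integer $K_2$ we set
$$R=m^{K_2},\qquad\kappa=R^{-3},\qquad\ell=R^9,\qquad L=R^{50}.$$
In this section $x\lesssim y$ means that $x\le m^Cy$ for large $m$, with $C$ independent of $K_2$ and of $\mathcal G$. This notation is used finitely many times. We fix $K_2\ge10$ so large that all the factors $m^C$ involved are at most $R^{1/2}$.

For each dipole $a$ of Section 3, choose $p_a\in\Lambda$ within distance $1$ of $R\zeta_a$. The *clusters* $S_a=p_a+(\Lambda\cap B_m)$ are disjoint and have the same cardinality $n_0\ge m^2$. Their union $S$ lies in $B_{3R}$, and $\#S\lesssim1$. We write $d_p=d_a$ for $p\in S_a$.

We place a copy of $S$ at each point of $\mathcal C=5\ell\Lambda\cap B_{L/2}$. The number $J$ of copies is comparable to $R^{82}$.

Fix an explicit smooth even function $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $(-1,1)$. Put
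$$q(x)=\chi(2r)r^2+1-\chi(2r),\quad r=\operatorname{dist}(x,\Lambda),\qquad F(s)=|s|\Big(1-\chi\Big(\frac s{\kappa m}\Big)\Big).$$
Both functions are smooth. We have $q=r^2$ for $r\le\frac14$, and $q\ge\frac1{16}$ elsewhere. Also $0\le F(s)\le|s|$, and $F(s)=|s|$ for $|s|\ge\kappa m$. Define
$$Q(x):=\varepsilon\,\chi\big((|x|-L)_+\big)\,q(x)-2\kappa\sum_{o\in\mathcal C}\sum_{p\in S}\chi(4|x-o-p|)\,F\big(d_p\cdot(x-o-p)\big).$$
This function vanishes outside $B_{L+1}$. Since $|F^{(j)}|\le C_j(\kappa m)^{1-j}$ for $j\ge1$,
$$\|Q\|_{C^2}\le C/m,\qquad\|Q\|_{C^j}\le C_jL^j.\tag{5.2}$$

**Proposition 5.1.** *Let $m$ be large, let $(W,\varphi)$ be tame with external potential $U$, and let $\theta\in[\frac12,2]$. Assume that*
$$H_{U+\theta Q/2}(W)\le H_{U+\theta Q/2}(Z)+1/L\tag{5.3}$$
*for every family $Z$ of $\#W$ points of $B_{4L}$. Then there are $o\in\mathcal C$ and a maximum cut $(\sigma_v)$ of $\mathcal G$ with the following property. For every $a=(v,j)$, the disc $B(o+p_a,\frac12)$ contains exactly one point $w$ of $W$, and*
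$$|w-o-p_a|\le\tfrac14,\qquad\sigma_v\,d_a\cdot(w-o-p_a)>1/L.$$

### 5.2. Proof of Proposition 5.1

**Step 1: A copy without defects.** Let $Z$ be given by Corollary 4.3. Since $Q\le q\mathbf 1_{B_{L+1}}$, we have $\mathbb E\sum_ZQ\le CL^{3/2}$. Taking expectations in (5.3) gives $\sum_WQ\le Cm^2L^{3/2}$.

In the other direction, $4\kappa r\le\frac\varepsilon2r^2+8\kappa^2/\varepsilon$. So $Q\ge\frac\varepsilon2q\mathbf 1_{B_L}$, up to a loss of $8\kappa^2/\varepsilon$ within distance $\frac14$ of $\mathcal C+S$. As $W$ is separated, it follows that
$$\sum_{W\cap B_L}q\lesssim L^{3/2}+\kappa^2J\lesssim\kappa^2J,$$
because $L^{3/2}=R^{75}$ and $\kappa^2J\ge cR^{76}$.

Each site of $\Lambda$ has at most one point of $W$ within distance $1/200$. Call it vacant if it has none. All but $C\sum_{W\cap B_L}q$ points of $W\cap B_L$ are that close to a site. By (4.1), the number of vacant sites in $B_L$ is therefore $\lesssim L+\kappa^2J\lesssim\kappa^2J$.

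The discs $B(o,2\ell)$, $o\in\mathcal C$, are disjoint. In one of them, the sum of $q$ over $W$ and the number of vacant sites are both $\lesssim\kappa^2$. This disc contains no vacant site, and each point of $W$ in it is within $1/200$ of a site.

Translate its centre to $0$ and let $\Lambda_0=\Lambda\cap B_{\ell+1}$. Then $W$ contains points $p+u_p$, $p\in\Lambda_0$, with
$$\|u\|\lesssim\kappa,$$
and its other points lie outside $B_{\ell+1/2}$. We extend $u$ by zero.

**Step 2: Reduction to a quadratic problem.** These points feel the external potential $U_1=\varphi+\sum_{p\in\Lambda_0}\log|\cdot-p-u_p|$. In $B_\ell$, the difference $Y=U_1-U_{\Lambda_0}$ satisfies $\Delta Y=2\pi(\rho-1)$ and
$$Y=\bar\varphi-\bar\varphi_\Lambda+\sum_{p\in\Lambda_0}\log\frac{\max(|\cdot-p-u_p|,1/L)}{\max(|\cdot-p|,1/L)}.$$
Hence $|Y|\le2m+C\log L+C\|u\|\sqrt{\log\ell}\le Cm$. Interior estimates give $|\nabla Y|\le Cm/\ell+C\ell/L\lesssim R^{-9}$ in $B_{\ell/2}$.

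Put $\mu=\theta\varepsilon$ and $\kappa'=\theta\kappa$. For $y\in\ell^2(\Lambda;\mathbb R^2)$ let
$$\|y\|_\mu^2:=\langle(A+\mu)y,y\rangle,\qquad\mathcal F(y):=\|y\|_\mu^2-2\kappa'\sum_{p\in S}F(d_p\cdot y_p).$$
Let $u''$ agree with $u$ outside $B_{R^3}$, with $\|u''\|\lesssim\kappa$. Move the points $p+u_p$ to $p+u''_p$ and apply (5.3) and (2.2). The cubic error is $\lesssim\kappa^3$. The contribution of $Y$ is $\lesssim R^{-9}R^3\kappa$, by the Cauchy–Schwarz inequality. Thus
$$\mathcal F(u)-\mathcal F(u'')\lesssim\kappa^2R^{-3}.\tag{5.4}$$

**Step 3: The competitor.** For $\tau\in\{\pm1\}^S$, let $f_\tau$ equal $\tau_pd_p$ on $S$ and zero elsewhere, and set $\Gamma(\tau)=\langle f_\tau,Gf_\tau\rangle$. By (5.1) and (2.4), for $p\in S_a$ and $p'\in S_b$,
$$d_a\cdot G(p-p')d_b\ge\tfrac14\qquad\text{if }a=b,\tag{5.5}$$
$$\Big|d_a\cdot G(p-p')d_b-\frac\beta{R^2}\operatorname{Re}\frac{d_ad_b}{(\zeta_a-\zeta_b)^2}\Big|\lesssim R^{-3}\qquad\text{if }a\ne b.\tag{5.6}$$
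In particular, the absolute values of all the terms with $a\ne b$ add up to $\lesssim R^{-2}$.

Choose any $\tau$ such that $\tau_p\,d_p\cdot u_p\ge-1/L$ on $S$, and let $y=u-\kappa'Gf_\tau$. Then $F(d_p\cdot u_p)\le\tau_pd_p\cdot u_p+2/L$, and completing the square gives
$$\mathcal F(u)\ge\|y\|_\mu^2-\kappa'^2\Gamma(\tau)-1/L.\tag{5.7}$$

Let $\sigma^*$ maximize $D$, and put $\tau^*_p=\sigma^*_a$ on $S_a$. Let $y'$ be the orthogonal projection of $y$, for $\|\cdot\|_\mu$, on the displacements vanishing on $S$. Define $u'=\kappa'Gf_{\tau^*}+y'$. For $p\in S$, (5.5) and (5.6) give
$$\tau^*_p\,d_p\cdot u'_p\ge\kappa'(n_0/4-1)\ge\kappa m.$$
So $F(d_p\cdot u'_p)=\tau_p^*d_p\cdot u'_p$, and
$$\mathcal F(u')=\|y'\|_\mu^2-\kappa'^2\Gamma(\tau^*)\le\|y\|_\mu^2-\kappa'^2\Gamma(\tau^*).\tag{5.8}$$

Since $\mu\le A+\mu\le C$, we have $\|u'\|\lesssim\kappa$. By the definition of $y'$, the field $(A+\mu)(u'-u)$ is supported in $S$, and its norm is $\lesssim\kappa$. Then (2.4) gives $|u'_p-u_p|\lesssim\kappa|p|^{-2}$ for $|p|\ge R^3$.

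Let $u''$ equal $u'$ in $B_{R^3}$ and $u$ outside. We get $\|u''-u'\|\lesssim\kappa R^{-3}$, and hence $|\mathcal F(u'')-\mathcal F(u')|\lesssim\kappa^2R^{-3}$. Together with (5.4), (5.7) and (5.8), this yields
$$\Gamma(\tau^*)-\Gamma(\tau)\lesssim R^{-3}.\tag{5.9}$$

**Step 4: Conclusion.** If $\tau$ were not constant on some cluster, (5.5) would show that the terms with $a=b$ contribute at least $1$ to $\Gamma(\tau^*)-\Gamma(\tau)$. This contradicts (5.9). So $\tau$ has a constant value $\sigma_a$ on each $S_a$.

This holds for every allowed choice of $\tau$, so no single $\tau_p$ can be reversed. Hence $\tau_pd_p\cdot u_p>1/L$ on $S$.

Finally, (5.6) and (5.9) give $\beta n_0^2\big(D(\sigma^*)-D(\sigma)\big)\lesssim R^{-1}$. Since $\beta n_0^2\ge1$, Lemma 3.1 applies. ∎

## 6. From the Plane to the Surface

### 6.1. Separation and potential bounds

Let $M=M_h$, with outer normal $\vec n$, and let $\mathcal H$ be the sum of the principal curvatures. For $x\ne y$ in $M$ put $b=\vec n(x)\cdot(x-y)/\|x-y\|^2$. The formula $\Delta_M=\Delta-\partial_{\vec n}^2-\mathcal H\partial_{\vec n}$, applied in $x$, gives
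$$\Delta_M(-\log\|x-y\|)=\mathcal Hb-2b^2,\qquad\Delta_M\|x-y\|^2=4-2\mathcal Hb\|x-y\|^2.$$
As $\|h\|_{C^2}\to0$, we have $\mathcal H\to2$ and, by Taylor's formula, $b\to\frac12$ uniformly. We take $\|h\|_{C^2}$ so small that the first expression lies in $[\frac14,1]$.

To cover Theorem 1.4 as well, consider the energy $\sum_{i\ne j}K(x_i,x_j)$, where
$$K(x,y)=-\log\|x-y\|+\tfrac12\big(\mathcal V(x)+\mathcal V(y)\big).$$
We assume that $\mathcal V$ is $C^2$, that $\|\mathcal V\|_{C^1}\le1$, and that $0\le\Delta_MK(\cdot,y)\le C$ away from $y$. The argument for separation below is classical; see [16], and [17] where it is credited to Lieb.

**Lemma 6.1.** *Let $n$ be large and let $X\in M^n$ have finite energy. Assume that moving one point never lowers the energy by more than $1$.*

1. *If $s$ is small and $n\Delta_MK(\cdot,y)\le s^{-2}$ on $M\cap B(x_i,s)$ for all $y$, then $\|x_i-x_j\|\ge s/10$ for all $j\neq i$.*
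2. *The potential $\Phi=\sum_jK(\cdot,x_j)$ satisfies $\Phi\le\min_M\Phi+C\log n$ at every point at distance at least $n^{-2}$ from $X$.*

*Proof.* Let $\Phi_{ij}=\sum_{l\ne i,j}K(\cdot,x_l)$. The function $\Phi_{ij}-s^{-2}\|\cdot-x_i\|^2$ is superharmonic on $M\cap B(x_i,s)$. So there is $y\in M$ with $\|y-x_i\|=s$ and $\Phi_{ij}(y)\le\Phi_{ij}(x_i)+1$. Moving $x_i$ to $y$ shows that $K(x_i,x_j)\le K(y,x_j)+\frac32$. Thus
$$e^2\|x_i-x_j\|\ge\|y-x_j\|\ge s-\|x_i-x_j\|,$$
which proves the first assertion. In particular, all distances are at least $c/\sqrt n$.

The function $\Phi$ is subharmonic outside $X$. Its maximum on the set in the second assertion is therefore attained at a point $x$ with $\|x-x_i\|=n^{-2}$ for some $i$. By separation,
$$\Phi(x)\le\sum_{j\ne i}K(x_i,x_j)+C\log n.$$
Moving $x_i$ to a minimum point of $\Phi$ shows that the last sum is at most $\min_M\Phi+C$. ∎

### 6.2. Construction of the surface

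We use the stereographic coordinate $z$, with $\omega=T(z)=(2z,|z|^2-1)/(1+|z|^2)$. Then
$$\|T(z)-T(z')\|=\frac{2|z-z'|}{\sqrt{(1+|z|^2)(1+|z'|^2)}}.\tag{6.1}$$
Let $k_0$ be large. For each $k\ge k_0$ put $m=2^k$, and let $\mathcal G_k$ be a graph as in Section 3. Let $L=L_k$ and $Q_k$ be given by Section 5, and let $n=n_k$ be an integer with
$$L^{20}\le n\le e^{\sqrt m}.\tag{6.2}$$

In the disc $\Omega_k=B(2^{-k},2^{-k}/10)$, take the squares of a grid of mesh $20L^2/\sqrt n$. We call them *blocks*. There are at least $cn/(m^2L^4)$ of them. In each block place a row of $L$ disjoint *cells*
$$\Big\{z=z_j+\frac w{\sqrt{\rho_jn}}:\ w\in B_{4L}\Big\},\qquad\rho_j=\frac14\Big(1+\frac jL\Big),\qquad j=1,\dots,L.$$
Using all these scalings spares us from computing the equilibrium density of the deformed surface.

Let $h_k=-Q_k(w)/(n-1)$ in each cell and $h_k=0$ elsewhere, and set $h=\sum_{k\ge k_0}h_k$. By (5.2),
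$$|h_k|\le\frac1n,\qquad|\nabla h_k|\le\frac1{\sqrt n},\qquad|\nabla^2h_k|\le\frac Cm,\qquad|\nabla^3h_k|\le n.\tag{6.3}$$
Thus $\|h\|_{C^2}\le C2^{-k_0}$. The function $h$ is supported in $\{|z|\le2^{1-k_0}\}$ and is smooth outside $z=0$.

**Definition 6.2.** A configuration of $n_k$ points with finite energy is **stable** if no displacement of at most $L_k^3$ points lowers its energy by more than $L_k^{-3}$.

**Lemma 6.3.** *Let $X\in M_h^{n_k}$ be stable. Every block of $\Omega_k$ contains a cell in which the points of $X$, written in the coordinate $w$, satisfy the hypotheses of Proposition 5.1 for some $\varphi$ and $\theta$.*

*Proof.* By Lemma 6.1, the distances in $X$ are at least $1/(10\sqrt n)$. In the coordinate $w$ of a cell they are therefore at least $1/50$. In particular a cell contains $O(L^2)$ points.

**Step 1: The kernel.** For $x=e^{h(\omega)}\omega$ and $x'=e^{h(\omega')}\omega'$,
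$$-\log\|x-x'\|=-\log\|\omega-\omega'\|-\frac{h(\omega)+h(\omega')}2-\Xi,\tag{6.4}$$
where
$$\Xi=\frac12\log\Big(1+\frac{4\sinh^2\big((h(\omega)-h(\omega'))/2\big)}{\|\omega-\omega'\|^2}\Big).$$
Let $\omega=T(z)$ with $z\in\Omega_k$. Call $\omega'$ *remote* if it lies in $T(\Omega_l)$ for some $l\ne k$, $l\geq k_0$.

If $\omega'$ is not remote, (6.3) gives
$$0\le\Xi\le C\min\big(n^{-1},\,n^{-2}\|\omega-\omega'\|^{-2}\big).$$
At most $C\sqrt n$ points of $X$ lie within distance $n^{-1/4}$ of $x$. So the sum of $\Xi$ over the non-remote points of $X$ is $O(n^{-1/2})$.

If $\omega'\in T(\Omega_l)$ is remote, regard $\Xi$ as a function of $z\in\Omega_k$ and of an independent variable $\eta\in[-\frac1n,\frac1n]$ standing for $h(\omega)$. With $r=\max(2^{-k},2^{-l})$, we have $\|\omega-\omega'\|\ge cr$ and $|\eta|,|h(\omega')|\le r^3$. Hence
$$|\nabla_z^j\partial_\eta^i\Xi|\le Cr^{4-3i-j}\qquad(i\le2,\ j\le3).$$
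Let $n\Psi(z,\eta)$ be the sum of these functions over the remote points of $X$. Then
$$|\nabla_z^2\Psi|+|\partial_\eta\Psi|\le C2^{-k_0},\qquad|\nabla_z^3\Psi|+|\nabla_z\partial_\eta\Psi|\le C,\qquad|\partial_\eta^2\Psi|\le Cm^2.\tag{6.5}$$

**Step 2: Choice of the cell.** Put
$$f(z)=\frac{n-1}2\log(1+|z|^2)-n\Psi(z,0),\qquad\tilde\rho=\frac{\Delta f}{2\pi n}.$$
By (6.5), on $\Omega_k$ the function $\tilde\rho$ is close to $1/\pi$ and has Lipschitz constant at most $C$. It varies by $O(L^{-8})$ on a block. Each block therefore contains a cell, with index $j$, for which $\rho:=\tilde\rho(z_j)/\rho_j$ satisfies $|\rho-1|\le2/L$.

Let $W$ be the set of $w$-coordinates of the points of $X$ in this cell. Let $\Pi$ be the Taylor polynomial of degree two of $f$ at $z_j$, and set
$$U(w)=\Pi(z)-\sum_{z'}\log|z-z'|,\qquad\theta=1+\frac{2n}{n-1}\partial_\eta\Psi(z_j,0).$$
The sum runs over the points $z'\neq\infty$ of $X$ outside the cell. Then $\Delta_wU=2\pi\rho$ and $\theta\in[\frac12,2]$.

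**Step 3: Verification of the hypotheses.** In the cell, Taylor's formula and (6.5) give
$$\frac{n-1}2\log(1+|z|^2)-n\Psi(z,h)=\Pi(z)-n\,\partial_\eta\Psi(z_j,0)\,h+O(L^3n^{-1/2}).$$
Replace $W$ by any family $Z$ of the same cardinality in $B_{4L}$. By (6.1), (6.4) and Step 1, the resulting configuration has energy
$$\mathrm{const}+H_{U+\theta Q_k/2}(Z)+O(L^5n^{-1/2}).$$
The error is $O(L^{-5})$, so stability implies (5.3).

Let $\varphi=U-\sum_{w\in W}\log|\cdot-w|$. The same expansion shows that $\Phi=\varphi+\mathrm{const}+O(1)$ in the cell. After adding a constant to $U$, Lemma 6.1 gives $|\varphi|\le C\log n$ at the points of $B_{3L+1}$ at distance at least $1/L$ from $W$. Inside the discs $B(w,1/L)$ we have $\Delta\bar\varphi=2\pi\rho$, so the maximum principle extends this bound to $\bar\varphi$ on $B_{3L}$. Since $C\log n\le m$ by (6.2), the pair $(W,\varphi)$ is tame. ∎

### 6.3. Reading the cut

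**Proposition 6.4.** *Given $\mathcal G_k$ and a configuration $X\in M_h^{n_k}$ of excess at most $n_kL_k^{-11}$, one can compute a maximum cut of $\mathcal G_k$ in time polynomial in $n_k$ and in the length of the description of $X$.*

*Proof.* As long as it is possible, move at most $L^3$ points so as to lower the energy by more than $L^{-3}$. This process serves only for the analysis and is not part of the algorithm. It stops after at most $nL^{-8}$ steps, at a stable configuration $X'$ which differs from $X$ in at most $nL^{-5}$ points.

There are more than $2nL^{-5}$ blocks, so $X$ and $X'$ coincide in one of them. By Lemma 6.3, the conclusion of Proposition 5.1 holds for $X$ itself in some cell.

The algorithm examines every cell and every $o\in\mathcal C$. For each vertex $v$, with $a=(v,0)$, it finds a point $w$ of $X$ which is nearest to $o+p_a$ up to an error $1/10$. It computes $d_a\cdot(w-o-p_a)$ within $1/L$ and assigns the sign of the result to $v$. If the cell is empty or the result is zero, the sign is arbitrary. This produces polynomially many cuts, one of which is maximum. The algorithm returns the best one. ∎

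## 7. Consequence: the Complexity of Fekete Points

### 7.1. A universal sequence of graphs

For positive integers $i,j,t$, consider the task of finding a word $y$ of length at most $t$ such that the $i$-th Turing machine accepts $(1^j,y)$ within $t$ steps. The Cook–Levin theorem and the reduction of [8] produce a simple graph for this task in time polynomial in $i+j+t$. If such a word exists, one is recovered in polynomial time from any maximum cut of this graph.

Fix $c_0>0$ small enough. For large $m=2^k$, the disjoint union of these graphs over $i,j,t\le m^{c_0}$ has at most $m$ vertices and $m$ edges. Let $\mathcal G_k$ be this union, completed by isolated vertices. It is computable in time polynomial in $m$, and a maximum cut of $\mathcal G_k$ restricts to a maximum cut of each of its parts. Consequently:

**(a)** If maximum cuts of $\mathcal G_k$ can be found in time $2^{O(k)}$, then (U) holds.

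**(b)** If they can be found in time $2^{O(k^2)}$, then every unary NP language is decidable in time $2^{O(\log^2j)}$ on input $1^j$. Writing binary inputs in unary gives $\mathrm{NE}\subset\mathrm{EXP}$, and padding gives $\mathrm{EXP}=\mathrm{NEXP}$.

We use these graphs in Section 6.2. For the sequences $n_k$ chosen below, $h$ is effective. Indeed, the $h_k$ have disjoint supports and $|h_k|\le1/n_k$. To compute $h$ within $1/j$ we therefore need only the scales with $n_k\le2j$, and these are given by explicit formulas of size polynomial in $j$.

### 7.2. Proof of Theorems 1.2 and 1.3

For Theorem 1.2, choose an integer $K_3\ge20$ with $K_3\delta>11$. Put $n_k=L_k^{K_3}=m^{K_4}$, where $K_4=50K_2K_3$. Then (6.2) holds for $k\ge k_0$ if $k_0$ is large. With $\alpha=1/(2K_4+2)$, interpolation in (6.3) gives
$$\|h_k\|_{C^{2,\alpha}}\le Cm^{-(1-\alpha)}m^{K_4\alpha}=Cm^{-1/2}.$$
Hence $h$ has the required norm and support when $k_0$ is large.

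The implications $1\Rightarrow2\Rightarrow3$ are clear. Assume 3. Since $n_k^{1-\delta}=o(n_kL_k^{-11})$, Proposition 6.4 applies to the output of the algorithm for all large $k$. We obtain a maximum cut of $\mathcal G_k$ in time $2^{O(k)}$, and (a) gives 4. The Appendix proves $4\Rightarrow1$.

For Theorem 1.3 take $n_k=2^{k^2}$. Again (6.2) holds for large $k$, and $\|h\|_{C^2}\le C2^{-k_0}$. Now $n_k^{1-\delta}=o(n_kL_k^{-11})$ for every $\delta>0$, and we conclude by Proposition 6.4 and (b). ∎

### 7.3. Proof of Theorem 1.4

Let $n_k=2^{k^2}$ and $\varrho_k=L_k^{20}/(n_k-1)$. The sequence $\varrho_k$ decays faster than every power of $2^{-k}$. Interpolating with rescaled copies of $\chi$, we obtain a smooth radial probability density $\varrho$ on $\mathbb C$ such that:

- $\varrho=\varrho_k$ on $\{\frac45\le2^k|z|\le\frac65\}$ for every $k\ge k_0$;
- $\varrho=\pi^{-1}(1+|z|^2)^{-2}$ for $|z|\ge2^{3-k_0}$;
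- $0\le\varrho\le C$, with $C$ independent of $k_0$.

The total mass is adjusted by adding a nonnegative bump in the annulus $\{2^{2-k_0}<|z|<2^{3-k_0}\}$. Let $V_0$ be the radial solution of $\Delta V_0=4\pi\varrho$ which equals $\log(1+|z|^2)$ for $|z|\ge2^{3-k_0}$.

Place in $\Omega_k$ at least $L_k^{17}$ disjoint cells of the form $\{z_j+L_k^{-10}w:\ w\in B_{4L_k}\}$. In each of them add $Q_k(w)/(n_k-1)$ to $V_0$, and call the result $V$. By (5.2), the derivatives of order $i$ of the added terms are at most $C_iL_k^{11i}/n_k$. Hence $V$ is $C^\infty$.

Define $\mathcal V(T(z))=V(z)-\log(1+|z|^2)$. This function is smooth and satisfies $\|\mathcal V\|_{C^1}\le C2^{-k_0}$. It is effective, as in Section 7.1, since $V_0$ is obtained by two radial integrations. By (6.1),
$$K=-\log|z-z'|+\frac{V(z)+V(z')}2-\log2,\qquad\Delta_{\mathbb S^2}K=\frac{(1+|z|^2)^2}8\Delta V.$$
In the cells $\Delta V=\varrho_k(4\pi+\Delta Q_k)$. So $0\le\Delta_{\mathbb S^2}K\le C$ everywhere off the diagonal.

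Let $X$ be a stable configuration of $n=n_k$ points. For points in $\Omega_k$, Lemma 6.1 applies with $s=L^{-10}/2$ and gives separation $1/40$ in the coordinate $w$. As a function of the points in any one cell, the energy is exactly $\mathrm{const}+H_{U+Q_k/2}$, where
$$U(w)=\frac{n-1}2V_0(z)-\sum_{z'}\log|z-z'|,\qquad\Delta_wU=2\pi.$$
The sum again runs over the points $z'\ne\infty$ outside the cell. Thus (5.3) holds with $\theta=1$. Tameness follows from the second part of Lemma 6.1, as in Step 3 of Lemma 6.3. So Proposition 5.1 applies in every cell.

A configuration of excess at most $L^{10}$ differs from a stable one in at most $L^{16}$ points, so the two coincide in some cell. The algorithm of Proposition 6.4 then finds a maximum cut of $\mathcal G_k$. Since $\log n_k=o(L_k^{10})$, the theorem follows from (b). ∎

## Appendix

**Proposition A.1.** *Assume (U). If $h$ is effective and $\|h\|_{C^2}$ is small, then configurations on $M_h$ with excess at most $1$ can be found in time polynomial in $n$.*

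*Proof.* We discretize as in [2], and may assume that $n$ is large. Consider configurations given by vectors of $n^{-4}\mathbb Z^3$ with lengths in $[\frac12,2]$ and distinct directions. They are described by $O(n\log n)$ bits, and their mutual distances are at least $n^{-C}$. We can therefore compute in polynomial time an approximation $\tilde E$ of their energy within $\frac18$.

By Lemma 6.1, a minimizer has mutual distances at least $c/\sqrt n$. Rounding it gives one of these configurations, with excess at most $\frac14$.

For an integer $b$ with $|b|\le n^3$, consider the task of finding such a configuration with $\tilde E\le b/4$. The pair $(n,b)$ can be coded by one integer of polynomial size in $n$, so this is a unary NP search problem. Run the algorithm given by (U) for every $b$, with a polynomial time limit, and check each answer. The answer for the least successful $b$ has excess at most $\frac14+\frac18+\frac14+\frac18<1$. ∎
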